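\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\cR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rot}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ins}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Controllability of no-slip Navier--Stokes flows]{No-slip Navier--Stokes flows:\\ Goh transformation and\\ small-time global controllability}
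\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the incompressible Navier--Stokes equations in a bounded smooth domain, with the no-slip condition on the whole boundary and a force acting in an arbitrary open subset. First, we prove that this system is globally approximately controllable in any positive time, which answers a question of J.-L.~Lions. The force can be taken in an explicit finite-dimensional space that does not depend on the viscosity. We then deduce small-time global exact null controllability in dimensions two and three.
\end{abstract}

\maketitle

\section{Introduction}

This article deals with the controllability of the system
\begin{equation}\label{NS}
\left\{
\begin{aligned}
&\partial_t u+u\cdot\nabla u-\nu\Delta u+\nabla q=f,\quad \dv u=0, &&\text{in }(0,T)\times\Omega,\\
&u=0, &&\text{on }(0,T)\times\partial\Omega.
\end{aligned}
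\right.
\end{equation}
Here $\Omega\subset\cR^d$ is a bounded domain, $u$ is the velocity, $q$ is the pressure and $\nu>0$ is the viscosity. The control $f$ is supported in a given open set $\omega\subset\Omega$. J.-L.~Lions \cite{Lions} asked whether every initial state can be driven arbitrarily close to every target in a prescribed time $T$. The companion question, whether every initial state can be driven exactly to rest in time $T$, is discussed in Coron et al. \cite{CMS}.

For the Euler equations, global controllability was proved by Coron \cite{CoronEuler} and Glass \cite{Glass}, who flush the domain with a large potential flow. The method extends to viscous fluids when there is no uncontrolled boundary, see Coron and Fursikov \cite{CF} and Fursikov and Imanuvilov \cite{FI}. Along an uncontrolled wall the flushing flow creates a boundary layer. Under Navier slip conditions this layer is weak, and it was treated by Coron \cite{CoronSlip} and by Coron, Marbach and Sueur \cite{CMS}. Under the no-slip condition, \emph{local} exact controllability is due to Imanuvilov \cite{Ima} and Fern\'andez-Cara et al. \cite{FGIP}. The global no-slip results known to us require a special geometry and an additional small force outside the control region. They were obtained by Guerrero et al. \cite{GIP} in a cube and by Coron, Marbach, Sueur and Zhang \cite{CMSZ} in a rectangle.

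A second line of work, started by Agrachev and Sarychev \cite{AS} and Shirikyan \cite{Shi}, uses finitely many forces that are spread over the whole domain. Agrachev \cite[Problem VII]{Agr} asked whether forces can be both finite-dimensional and localized. Results in this direction on the two-dimensional torus are given in Nersesyan and Rissel \cite{NR} and, for Boussinesq flows, in Rissel \cite{Ris}.

We answer Lions' question affirmatively for every bounded smooth domain, every $\omega$ and every $d\geq2$, with no additional force. At most $d^2+d+2$ scalar controls are needed. Global exact null controllability follows for $d=2,3$.

Our starting point is Goh's transformation \cite{Goh}, as it is used by Aronna \cite{Aro} for singular optimal control problems. One replaces an affine control by its primitive, allows this primitive to jump, and integrates by parts until the estimates involve the primitive only. We apply this principle first to the force, and then to a large oscillating velocity field, whose primitive is its flow map. Our field is a sum of multipoles of order about $n$, generated in a small ball. It is exponentially large near the ball and exponentially small at the wall. Nevertheless, its flow stays bounded and carries the ball over a fixed distance. Since the estimates depend only on the flow, we can let $n\to\infty$ and conclude that forces in a ball of twice the radius can be simulated. In this way the control region spreads over $\Omega$, and no large boundary layer has to be analysed.

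Several ingredients are borrowed. The saturation of the set of directions available in small time comes from Jurdjevic and Kupka \cite{JK} and from \cite{AS,Shi,GHM}. Diffeomorphisms realized in small time appear, for Schr\"odinger equations, in Beauchard and Pozzoli \cite{BP}. The mean transport of vorticity by an oscillating potential flow is the Stokes drift, see Craik and Leibovich \cite{CL}. Harmonic approximation was used to displace fluid regions by Glass and Horsin \cite{GH}, and approximation by polynomials without low-order terms was studied by Lorentz \cite{Lor}.

Section \ref{SecPb} contains the setting and the main results. Goh's transformation of the force is carried out in Section \ref{SecGoh}. We construct the oscillating fields in Section \ref{SecFlow} and use them in Section \ref{SecGrow} to enlarge the control region. Section \ref{SecFinite} provides the finite-dimensional space of controls, and the proofs are completed in Section \ref{SecProof}.

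\vspace{8pt}

\noindent\textbf{Notations.}
We write $B(x,r)$ for an open ball, $B_r:=B(0,r)$, and $\|\cdot\|_p$ for the norm of $L^p(\Omega)$. We set $(a\otimes b)_{ij}:=a_ib_j$, $a\wedge b:=a\otimes b-b\otimes a$ and $(\dv F)_j:=\sum_i\partial_iF_{ij}$. The divergence of an antisymmetric matrix field is solenoidal, that is, divergence-free. For solenoidal $a$ and $b$,
\begin{equation}\label{bracket}
\dv(a\wedge b)=[a,b]:=a\cdot\nabla b-b\cdot\nabla a .
\end{equation}
Diffeomorphisms act on velocities and forces as on $1$-forms: $\Phi^*w:=D\Phi^\top (w\circ\Phi)$ and $\Phi_*:=(\Phi^{-1})^*$. In particular, they map gradients to gradients. The time-one flow of a field $Z$ is $\exp Z$. Finally,
\[
(\cL_Yw)_i:=\sum_j(Y_j\partial_jw_i+w_j\partial_iY_j),\qquad
(\rot_Yw)_i:=\sum_jw_j(\partial_jY_i-\partial_iY_j).
\]
Thus $\cL_Y$ is the Lie derivative of forms, and $\rot_Y$ vanishes when $Y$ is a gradient.

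\section{Statement of the problem and main results}\label{SecPb}

\subsection{Functional setting}

\begin{assumption}\label{Ass}
The set $\Omega\subset\cR^d$, $d\geq2$, is open, bounded and connected, with $C^\infty$ boundary. The set $\omega\subset\Omega$ is open and nonempty, and $2d\leq p<\infty$.
\end{assumption}

Let $X:=L^p_\sigma(\Omega)$ be the closure in $L^p$ of the solenoidal fields in $C_c^\infty(\Omega)$. Let $\Pi$ be the Helmholtz projection onto $X$, whose kernel consists of gradients, and let $A:=-\Pi\Delta$ be the Stokes operator with the no-slip condition. The substitution $u(t)=\nu\tilde u(\nu t)$, $f(t)=\nu^2\tilde f(\nu t)$ preserves any linear space of values for the force. We may therefore take $\nu=1$ in all formulas.

We use the following classical facts \cite{FM,Giga81,Giga85,GM}. The projection $\Pi$ is bounded on $L^p$ and on $W^{1,p}$, and $-A$ generates a bounded analytic $C_0$-semigroup on $X$. For bounded $t>0$,
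\begin{align}
\|e^{-tA}\Pi\dv F\|_p&\leq Ct^{-\frac12-\frac d2(\frac1m-\frac1p)}\|F\|_m, && m\in\{p/2,p\},\label{S1}\\
\|Ae^{-tA}v\|_p&\leq Ct^{\alpha-1}\|v\|_{W^{1,p}}, && v\in X\cap W^{1,p},\ \ \alpha:=\tfrac1{4p}.\label{S2}
\end{align}
In \eqref{S2} the field $v$ need not vanish on $\partial\Omega$. Indeed, by \cite{Giga85}, $D(A^\alpha)$ is the intersection of $X$ with the domain of the same power of the Dirichlet Laplacian, and the latter contains $W^{1,p}$ because $2\alpha<1/p$.

Set
\[
Q(u,v)(t):=\int_0^te^{-(t-s)A}\Pi\dv(u\otimes v)(s)\dd s .
\]
By \eqref{S1}, this bilinear map has norm $O(\tau^{1/4})$, as $\tau\to0$, on bounded measurable functions $[0,\tau]\to X$ with the supremum norm. A \emph{strong solution} of \eqref{NS} is a function $u\in C([0,\tau];X)$ such that
\begin{equation}\label{mild}
u+Q(u,u)=z,\qquad z(t):=e^{-tA}u_0+\int_0^te^{-(t-s)A}\Pi f(s)\dd s .
\end{equation}
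Strong solutions exist locally in time. When $f=0$ we call them \emph{free}, and they are smooth on $(0,\tau]\times\overline\Omega$, see \cite{GM}.

\begin{lemma}[Stability]\label{stab}
The equation $u+Q(u,u)=z$ has at most one bounded measurable solution $u:[0,\tau]\to X$. The set of $z$ for which it has one is open in the supremum norm, and $u$ depends continuously on $z$.
\end{lemma}

\begin{proof}
For bounded $u,u'$, the map $v\mapsto Q(u,v)+Q(v,u')$ is a Volterra operator with a weakly singular kernel. Its spectral radius is therefore zero. This gives uniqueness, and the other claims follow from the Inverse Function Theorem.
\end{proof}

\subsection{Main results}

\begin{theorem}[Global approximate controllability]\label{main}
Under Assumption \ref{Ass}, there is a space $E\subset C_c^\infty(\omega;\cR^d)$ of dimension at most $d^2+d+2$, depending only on $\omega$, with the following property. For all $\nu,T,\eps>0$ and all $u_0,u_1\in X$, there exists $f\in C_c^\infty((0,T);E)$ such that the strong solution of \eqref{NS} with $u(0)=u_0$ exists on $[0,T]$ and
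\[
\|u(T)-u_1\|_p<\eps .
\]
\end{theorem}

By a \emph{weak solution} we mean a distributional solution in the Leray class $C_w([0,T];L^2_\sigma)\cap L^2(0,T;H^1_0)$.

\begin{corollary}\label{cor}
Let $d\in\{2,3\}$, $\nu,T>0$ and $u_0\in L^2_\sigma(\Omega)$.
\begin{itemize}
\item[(i)] For all $u_1\in L^2_\sigma(\Omega)$ and $\eps>0$, there are $f\in C_c^\infty((0,T);E)$ and a weak solution of \eqref{NS} with $u(0)=u_0$ and $\|u(T)-u_1\|_2<\eps$.
\item[(ii)] Let $\bar u$ be a free strong solution on $[0,T]$, for instance $\bar u=0$. There are $f\in L^2((0,T)\times\omega)$ and a weak solution of \eqref{NS} with $u(0)=u_0$ and $u(T)=\bar u(T)$.
\end{itemize}
\end{corollary}

\begin{remark}
Corollary \ref{cor} also gives controllability from any nonempty open part $\Gamma$ of $\partial\Omega$, with the no-slip condition on $\partial\Omega\setminus\Gamma$. It suffices to enlarge $\Omega$ across $\Gamma$, place $\omega$ in the added region and extend the data by zero. The restriction of the controlled solution to $\Omega$ then approaches $u_1$, or reaches $0$.
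\end{remark}

\begin{remark}
Agrachev's question is stated for solenoidal forces on a torus, and other boundary conditions are proposed as variants. Theorem \ref{main} concerns the no-slip variant, and we do not require the elements of $E$ to be solenoidal.
\end{remark}

\section{Goh transformation}\label{SecGoh}

Until Section \ref{SecFinite}, $E$ is an arbitrary linear subspace of $C_c^\infty(\omega;\cR^d)$. Goh's change of variables is
\[
y(t):=\int_0^t\Pi f(s)\dd s,\qquad \xi:=u-y .
\]
The equation for $\xi$ contains $y$ but not its derivative, so it remains meaningful when $y$ jumps. A jump of $y$ translates the state $u$. In this section we show that jumps and forces can be exchanged for one another.

\subsection{Realizable maps}
Let $\cA_\tau(u_0)$ be the set of states reached from $u_0$, in time at most $\tau$, by strong solutions with piecewise constant $E$-valued controls.

\begin{definition}
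A continuous map $\cT$ from an open subset of $X$ into $X$ is \emph{realizable in time $\tau\geq0$} if $\cT(u)\in\overline{\cA_{\tau'}(u)}$ for every $u$ in its domain and every $\tau'>\tau$.
\end{definition}

By Lemma \ref{stab}, the free evolution over a time $\tau$ is realizable in time $\tau$.

\begin{lemma}\label{comp}
If $\cT_1$ and $\cT_2$ are realizable in times $\tau_1$ and $\tau_2$, then $\cT_2\circ\cT_1$ is realizable in time $\tau_1+\tau_2$.
\end{lemma}

\begin{proof}
Let $\tau_i'>\tau_i$. Choose $u'\in\cA_{\tau_1'}(u)$ so close to $\cT_1(u)$ that $\cT_2(u')$ is defined and close to $\cT_2(\cT_1(u))$. Then choose an element of $\cA_{\tau_2'}(u')$ close to $\cT_2(u')$.
\end{proof}

Define
\begin{gather*}
\cC:=\{v\in X:\ u\mapsto u+\lambda v\text{ is realizable in time }0\text{ for all }\lambda\geq0\},\\
\cV:=\cC\cap(-\cC).
\end{gather*}
By Lemma \ref{comp}, $\cC$ is a closed convex cone and $\cV$ is a closed subspace. Moreover,
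\begin{equation}\label{EinV}
\Pi E\subset\cV .
\end{equation}
To see this, take $\chi\in E$ and apply the force $\delta^{-1}\chi$ on $[0,\delta]$. As $\delta\to0$, the function $z$ in \eqref{mild} stays bounded, $z(\delta)\to u_0+\Pi\chi$, and the norm of $Q$ tends to zero. Hence the solution exists on $[0,\delta]$ for small $\delta$, and $u(\delta)\to u_0+\Pi\chi$.

\subsection{Replacing forces by jumps}

\begin{proposition}\label{Goh}
Let $u$ be a strong solution on $[0,\tau]$ for a force $f$ with $\Pi f\in C([0,\tau];\cV)$. Then $u(\tau)\in\overline{\cA_{\tau'}(u(0))}$ for every $\tau'>\tau$.
\end{proposition}

\begin{proof}
The primitive $y$ takes values in $\cV$. Replace it by a step function with jumps at $t_i:=i\tau/N$, that is, set
\[
z^N(t):=e^{-tA}u(0)+\sum_{0<t_i\leq t}e^{-(t-t_i)A}\big(y(t_i)-y(t_{i-1})\big).
\]
Since the semigroup is strongly continuous and $\Pi f$ has compact range, $z^N\to z$ uniformly. By Lemma \ref{stab}, the corresponding solution $u^N$ exists for large $N$, and $u^N(\tau)\to u(\tau)$. The state $u^N(\tau)$ is obtained from $u(0)$ by alternating free evolutions, of total duration $\tau$, with translations by elements of $\cV$. We conclude by Lemma \ref{comp}.
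\end{proof}

\begin{definition}
An open set $U\subset\Omega$ is \emph{active} if $\Pi\chi\in\cV$ for every $\chi\in C_c^\infty(U;\cR^d)$.
\end{definition}

Any union of active sets is active, by a partition of unity. Our aim is to show that $\Omega$ is active.

\section{Almost potential flows with a prescribed drift}\label{SecFlow}

This section takes place in $\cR^d$ and does not involve \eqref{NS}. Fix a smooth function $g$ equal to $1/(d-1)$ on $[0,3]$ and to $0$ on $[4,\infty)$. For a unit vector $e$, set
\begin{equation}\label{Z}
Z_e:=\dv\big(g(|x|)\,x\wedge e\big).
\end{equation}
This field is solenoidal and compactly supported. It equals $e$ on $B_3$, and $Z_{-e}=-Z_e$.

\begin{proposition}\label{flows}
For each integer $k\geq2$ there is $R=R(d,k)\geq10$ with the following property. For each unit vector $e$ there are solenoidal fields $v_n\in C_c^\infty((0,1)\times B_R;\cR^d)$ such that:
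\begin{itemize}
\item[(i)] $v_n=v_n^\ins+\nabla\phi_n+v_n^\out$, where $v_n^\ins$, $\phi_n$ and $v_n^\out$ are smooth and compactly supported in $(0,1)\times B_R$, and $v_n^\ins$ is supported in $(0,1)\times B_1$;
\item[(ii)] as $n\to\infty$,
\[
\sigma_n:=\sup_{s\in[0,1]}\Big(\|\partial_sv_n^\out(s)\|_{C^k}+\|v_n^\out(s)\|_{C^k}\big(1+\|v_n(s)\|_{C^k}\big)\Big)\to0;
\]
\item[(iii)] if $\Phi_n(s)$ is the flow of $v_n$, then $\Phi_n(s)^{\pm1}-\id$ is bounded in $C^k$ uniformly in $n$ and $s$, and $\Phi_n(1)\to\exp Z_e$ in $C^1$.
\end{itemize}
\end{proposition}

We first approximate $Z_e$ by a sum of Lie brackets of multipole fields. It is essential that the constant $\Lambda$ below does not depend on $R$.

\begin{lemma}\label{brackets}
There is an integer $\Lambda=\Lambda(d,k)\geq2$ such that the following holds for every $R\geq\Lambda^{200}$. For all large $n$ there are $J\leq\Lambda^n$ pairs of solenoidal fields $\zeta_j,\zeta_j'\in C_c^\infty(B_R)$ with
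\begin{equation}\label{sumbr}
\sum_{j=1}^J\big(\|\zeta_j\|_{C^{k+2}}+\|\zeta'_j\|_{C^{k+2}}\big)\leq\Lambda^n,\qquad
\sum_{j=1}^J[\zeta_j,\zeta_j']\underset{n\to\infty}{\longrightarrow} Z_e\ \text{ in }C^k .
\end{equation}
Each of these fields has the form $\zeta^\ins+\nabla\phi+\zeta^\out$, with $\zeta^\ins\in C_c^\infty(B_1)$, $\phi,\zeta^\out\in C_c^\infty(B_R)$ and
\begin{equation}\label{tail}
\|\zeta^\out\|_{C^k}\leq\Lambda^nR^{-n/100}.
\end{equation}
\end{lemma}

\begin{proof}
In this proof $R\geq10$, and the constants $C$ depend only on $d$ and $k$.

\textit{Part I. Truncated multipoles.}
Let $\theta$ be a radial cutoff equal to $1$ for $1/2\leq|x|\leq R-2$ and supported in $1/4\leq|x|\leq R-1$, with derivatives bounded independently of $R$. Let $\varphi$ be harmonic on $\cR^d\setminus\{0\}$ and homogeneous of degree $-(l+d-2)$, where $l\geq1$. Euler's identity gives $\dv(x\wedge\nabla\varphi)=-l\nabla\varphi$. Therefore
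\[
\zeta[\varphi]:=-l^{-1}\dv(\theta\,x\wedge\nabla\varphi)
\]
is solenoidal, and $\zeta[\varphi]-\nabla(\theta\varphi)$ is supported in the two shells that carry $\nabla\theta$. Its parts in the inner and the outer shell define $\zeta^\ins$ and $\zeta^\out$.

Let $P$ run over a basis of the homogeneous harmonic polynomials of degree $l$, orthonormal for the normalized measure on the unit sphere. Set $\varphi_P:=P(x)|x|^{-(2l+d-2)}$. On that sphere, $\sum_PP^2$ equals the number of basis elements, which lies between $1$ and $C^l$. Interior estimates for harmonic functions on $B(x,|x|/2)$ then yield
\begin{equation}\label{phiest}
|D^i\varphi_P(x)|\leq C^l|x|^{-l-i},\qquad |x|\geq1/4,\quad 0\leq i\leq k+7 .
\end{equation}
Consequently, $\zeta[\varphi_P]$ and $\zeta[\partial_e\varphi_P]$ have $C^{k+3}$ norms at most $C^l$. On $\{|x|\geq R-2\}$, these fields and their parts $\zeta^\out$ have $C^{k+3}$ norms at most $C^lR^{-l}$.

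\textit{Part II. The drift generated by one degree.}
Consider
\[
T_l^e:=\sum_P\zeta[\varphi_P]\wedge\zeta[\partial_e\varphi_P].
\]
This sum is linear in $e$ and independent of the orthonormal basis. Hence it is equivariant under the simultaneous action of $O(d)$ on $x$ and $e$. The orthogonal maps fixing $x$ and $e$ show that $T_l^e(x)$ is a multiple of $x\wedge e$. By linearity and equivariance,
\[
T_l^e(x)=g_l(|x|)\,x\wedge e,\qquad\text{where}\quad (d-1)|x|^2g_l(|x|)=\sum_{i,j}x_i\,(T_l^{e_j})_{ij}(x).
\]
For $1/2\leq|x|\leq R-2$, the last sum equals
\[
\sum_P\Big((x\cdot\nabla\varphi_P)\Delta\varphi_P-\tfrac12\,x\cdot\nabla|\nabla\varphi_P|^2\Big)=(l+d-1)\sum_P|\nabla\varphi_P|^2 .
\]
The function $\sum_P|\nabla\varphi_P|^2$ is radial and homogeneous of degree $-2(l+d-1)$. On the unit sphere it is at least $(l+d-2)^2\sum_PP^2\geq1$. We obtain
\begin{equation}\label{gl}
g_l(r)=\gamma_l\,r^{-2(l+d)}\quad\text{for }1/2\leq r\leq R-2,\qquad\text{with }\gamma_l\geq1 .
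\end{equation}

\textit{Part III. Approximation of the profile.}
The function $F(s):=g(s^{-1/2})$ is smooth on $[0,4]$ and vanishes on $[0,1/16]$. Its Bernstein polynomials
\[
F_n(s):=\sum_{i=0}^nF\Big(\frac{4i}n\Big)\binom ni\Big(\frac s4\Big)^i\Big(1-\frac s4\Big)^{n-i}=:\sum_mc_{n,m}s^m
\]
converge to $F$ on $[0,4]$ together with all derivatives. Only the powers $n/64<m\leq n$ occur, and $\sum_m|c_{n,m}|\leq(3/2)^n\sup|F|$. For large $n$, these powers satisfy $m-d\geq n/100$. Set
\[
G_n:=\sum_mc_{n,m}\,\gamma_{m-d}^{-1}\,g_{m-d}.
\]
By \eqref{gl}, $G_n(r)=F_n(r^{-2})$ on $[1/2,R-2]$, so $G_n\to g$ in $C^{k+1}$ on this interval. By \eqref{bracket}, $\dv(G_n\,x\wedge e)$ is the sum of the brackets of the pairs
\begin{equation}\label{pairs}
\big(c_{n,m}\gamma_{m-d}^{-1}\,\zeta[\varphi_P],\ \zeta[\partial_e\varphi_P]\big),\qquad \deg P=m-d .
\end{equation}

\textit{Part IV. Correction inside the ball.}
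Take a radial $\vartheta\in C_c^\infty(B_{3/4})$ equal to $1$ near $\overline{B_{1/2}}$. There is a radial $\Gamma_n\in C_c^\infty(B_{3/4})$ with $\nabla\Gamma_n=\vartheta\,(g-G_n)\,x$, and $\|\Gamma_n\|_{C^{k+3}}\leq C^n$. Let $a_i\in C_c^\infty(B_1)$ be solenoidal and equal to $e_i$ on $B_{3/4}$; such fields are obtained as in \eqref{Z}. Then
\[
\dv(\nabla\Gamma_n\wedge e)=\sum_{i=1}^d\partial_i\dv(\Gamma_n\,e_i\wedge e)=\sum_{i=1}^d\big[a_i,\dv(\Gamma_n\,e_i\wedge e)\big].
\]
We add these $d$ pairs, for which $\phi=0$ and $\zeta^\out=0$, to the list \eqref{pairs}.

By Part I, the number of pairs and the sum of their norms are at most $\Lambda^n$, and \eqref{tail} holds, for a suitable $\Lambda=\Lambda(d,k)$. We may also assume that the sum of their $C^{k+2}$ norms on $\{|x|\geq R-2\}$ is at most $\Lambda^nR^{-n/100}$. Finally,
\[
\sum_j[\zeta_j,\zeta_j']-Z_e=\dv\big((1-\vartheta)(G_n-g)\,x\wedge e\big).
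\]
On $B_{R-2}$ this tends to zero in $C^k$ by Part III. Elsewhere $Z_e=0$, and the brackets tend to zero because $\Lambda^nR^{-n/100}\leq\Lambda^{-n}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flows}]
Take $R:=\Lambda^{2100}$, $N:=\Lambda^{8n}$ and $\eps:=N^{-1/2}$. A \emph{cycle} consists in following, for $j=1,\dots,J$ in turn, the time-one flows of
\[
\eps\zeta_j,\quad\eps\zeta_j',\quad-\eps\zeta_j,\quad-\eps\zeta_j' .
\]
We perform $N$ cycles in unit time. More precisely, fix $\beta\in C_c^\infty(0,1)$ with $\beta\geq0$ and $\int\beta=1$. Divide $[0,1]$ into $4JN$ equal intervals, numbered from $0$. On the $i$th one, let $v_n$ be the corresponding field multiplied by $4JN\beta(4JNs-i)$. Property (i) follows from Lemma \ref{brackets}. Since $JN\leq\Lambda^{9n}$, we get $\sigma_n\leq C\Lambda^{20n}R^{-n/100}=C\Lambda^{-n}$, which is (ii).

To prove (iii), consider a time-dependent field $v$ with $\rho:=\int\|v(s)\|_{C^{k+2}}\dd s\leq1$. Its flow is $\id+O(\rho)$ in $C^k$ at all times. Iterating the integral equation shows that the final map is
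\[
\id+\int v(s)\dd s+\iint_{s'<s}v(s')\cdot\nabla v(s)\dd s'\dd s+O(\rho^3)\quad\text{in }C^k,
\]
with constants depending only on $d$ and $k$. For one cycle, $\rho\leq2\eps\Lambda^n$, so that $\rho^3\leq8N^{-1}\Lambda^{-n}$. Each group of four fields has zero integral and contributes $\eps^2[\zeta_j,\zeta_j']$ to the double integral. By \eqref{sumbr}, the map $\Theta_n$ of one cycle satisfies
\[
\Theta_n=\id+N^{-1}\big(Z_e+o(1)\big)\quad\text{in }C^k .
\]

It follows that $\|D\Theta_n^i\|_\infty\leq(1+C/N)^i$. For $2\leq m\leq k$, once the derivatives of lower order are bounded, the chain rule gives
\[
\|D^m\Theta_n^{i+1}\|_\infty\leq(1+C/N)\|D^m\Theta_n^i\|_\infty+C/N .
\]
Hence $\Theta_n^i-\id$ is bounded in $C^k$ for $i\leq N$. An incomplete cycle is $\id+O(\rho)$, so $\Phi_n(s)-\id$ is bounded in $C^k$ as well. The same holds for the inverses, since the Jacobians equal $1$. Finally, $\Phi_n(1)=\Theta_n^N$ is a consistent one-step scheme for $\dot x=Z_e(x)$. It converges to $\exp Z_e$ uniformly, and hence in $C^1$ by interpolation.
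\end{proof}

\section{Enlargement of the control region}\label{SecGrow}

We fix an integer $k=k(d)\geq d+4$, large enough for the linear estimate \eqref{parab} below, and we let $R$ be given by Proposition \ref{flows}.

\begin{theorem}[Doubling of active balls]\label{double}
If $B(x_0,r)$ is active and $B(x_0,2Rr)\subset\Omega$, then $B(x_0,2r)$ is active.
\end{theorem}

The notions of Section \ref{SecGoh} are covariant under translations and under the scaling $u\mapsto r\,u(r^2t,rx)$, applied also to $\Omega$ and $E$. We thus assume throughout this section that $B_1$ is active and $B_{2R}\subset\Omega$. The theorem rests on the next result.

\begin{proposition}\label{transport}
For every unit vector $e$, the map $\cT_eu:=\Pi(\exp Z_e)_*u$ is realizable in time $0$.
\end{proposition}

\subsection{The equation for the remainder}
Let $u_0\in X\cap C^\infty(\overline\Omega)$. With the fields of Proposition \ref{flows}, set
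\[
\delta:=\sigma_n^{1/2}+1/n,\qquad Y(t):=\delta^{-1}v_n(t/\delta),\qquad\Phi(t):=\Phi_n(t/\delta),
\]
and define $Y^\ins$ and $Y^\out$ in the same way as $Y$. Then $\delta\to0$, and $\Phi$ is the flow of $Y$. It preserves volume and is the identity outside $B_R$. For $\star\in\{\ins,\out\}$ put
\[
F^\star[w]:=\partial_tY^\star-\Delta Y^\star+\rot_{Y^\star}(Y+w).
\]
By Proposition \ref{flows}(ii), $F^\out[w]$ is a pointwise affine function of $w$. Its coefficients are supported in $B_R$ and bounded in $C^{k-2}$, uniformly in $n$ and $t$.

Let $w$ solve, in the integral sense,
\begin{equation}\label{weq}
\begin{gathered}
\partial_tw+Aw+\Pi\cL_Yw=\Pi G,\qquad w(0)=u_0,\\
G:=-\dv(w\otimes w)-F^\out[w].
\end{gathered}
\end{equation}
The term $\cL_Yw$ is $\dv(Y\otimes w)$ plus a term of order zero. Hence, for fixed $n$, \eqref{S1} and a contraction argument give a solution that is continuous with values in $X$ and persists as long as $\|w\|_p$ stays bounded. In view of the identity
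\[
(Y+w)\cdot\nabla(Y+w)=w\cdot\nabla w+\cL_Yw+\rot_Y(Y+w)+\tfrac12\nabla|Y|^2
\]
and of Proposition \ref{flows}(i),
\begin{equation}\label{uNS}
u:=Y+w\ \text{ is a strong solution of \eqref{NS} with force }F^\ins[w].
\end{equation}
This force is supported in $B_1$.

The coefficient $Y$ in \eqref{weq} is unbounded as $n\to\infty$. The two lemmas below estimate $w$ in terms of $\Phi$ instead. In both, we suppose that $\delta\leq1$ and that, for some $M$ and some $t_*\leq\delta$,
\begin{equation}\label{boot}
\|w(t)\|_p\leq M\quad\text{on }[0,t_*].
\end{equation}
Constants denoted by $C_M$ may depend on $M$ and $u_0$, but not on $n$ or $t_*$.

\subsection{Estimates in terms of the flow}

\begin{lemma}[Interior estimate]\label{interior}
Under \eqref{boot}, $\|w(t)\|_{C^2(\overline{B_R})}\leq C_M$ on $[0,t_*]$.
\end{lemma}

\begin{proof}
Below, time norms are taken on $(0,t_*)$ and local spaces refer to $B_{2R}$. ``Bounded'' means bounded by some $C_M$. We claim that, for $0\leq m\leq d+2$,
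\begin{equation}\label{gain}
\begin{gathered}
w\text{ and }w\otimes w\text{ bounded in }L^2H^m_{\rm loc}\\
\Longrightarrow\quad w\text{ bounded in }L^\infty H^m_{\rm loc}\cap L^2H^{m+1}_{\rm loc}.
\end{gathered}
\end{equation}
The vorticity $2$-form $\varpi:=\mathrm{d}w$ satisfies $\partial_t\varpi+\cL_Y\varpi-\Delta\varpi=\mathrm{d}G$ in distributions. Let $\theta\in C_c^\infty(B_{2R})$ be equal to $1$ on $B_\rho$, where $R<\rho<2R$ is arbitrary. Multiplication by $\theta$ commutes with $\cL_Y$. Thus $\eta:=\Phi^*(\theta\varpi)$ solves, on $\cR^d$,
\[
\partial_t\eta-\Phi^*\Delta\Phi_*\eta=S,\qquad S:=\Phi^*\big(\theta\,\mathrm{d}G-2\nabla\theta\cdot\nabla\varpi-(\Delta\theta)\varpi\big).
\]
The field $Y$ no longer appears. By Proposition \ref{flows}(iii), $\Phi^*\Delta\Phi_*$ is a second order operator with scalar, uniformly elliptic principal part, and its coefficients are bounded in $C^{k-3}$. G\aa rding's inequality gives the energy estimate
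\begin{equation}\label{parab}
\|\eta\|_{L^\infty H^{m-1}}+\|\eta\|_{L^2H^m}\leq C\big(\|\eta(0)\|_{H^{m-1}}+\|S\|_{L^2H^{m-2}}\big).
\end{equation}
The constant involves no time derivative of the coefficients, and the number of space derivatives it involves depends only on $d$. This is how $k$ is chosen. For fixed $n$ the coefficients are smooth, so distributional solutions are unique and \eqref{parab} applies to $\eta$.

Under the hypothesis in \eqref{gain}, $S$ is bounded in $L^2H^{m-2}$, while $\eta(0)=\theta\,\mathrm{d}u_0$ is fixed and smooth. Hence $\varpi$ is bounded in $L^\infty H^{m-1}_{\rm loc}\cap L^2H^m_{\rm loc}$. Since $\dv w=0$, interior elliptic regularity and \eqref{boot} prove \eqref{gain}.

The hypothesis in \eqref{gain} holds for $m=0$, because $p\geq4$. The fractional Leibniz rule and the embedding $H^{1/2}\subset L^{2d/(d-1)}$ give
\[
\|\theta w\otimes\theta w\|_{H^{m+1/2}}\leq C\|\theta w\|_{L^{2d}}\|\theta w\|_{H^{m+1}} .
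\]
As $p\geq2d$, the conclusion of \eqref{gain} for $m$ implies its hypothesis for $m+1/2$. After finitely many steps we reach $m=d+2$, and $H^{d+2}\subset C^2$.
\end{proof}

The next lemma takes the wall into account. It is a second Goh transformation: up to a bounded error, the large term $\Pi\cL_Yw$ is the time derivative of a bounded one, and we integrate it by parts.

\begin{lemma}[Global estimate]\label{global}
Under \eqref{boot}, for $t\in[0,t_*]$,
\[
\|\Pi\Phi(t)^*w(t)-e^{-tA}u_0\|_p\leq C_M\,\delta^\alpha .
\]
\end{lemma}

\begin{proof}
Set $H:=\Delta w+G$ and
\[
h:=w-\Phi^*w,\qquad h_1:=H-\Phi^*H .
\]
Both $h$ and $h_1$ are supported in $B_R$, and $h(0)=0$. By Lemma \ref{interior},
\begin{equation}\label{hbound}
\|\Pi h(t)\|_{W^{1,p}}+\|h_1(t)\|_p\leq C_M .
\end{equation}

Let $\psi\in C_c^\infty(\Omega)$ be solenoidal, and let $\psi^t:=(D\Phi(t)\psi)\circ\Phi(t)^{-1}$. Since $\Phi$ preserves volume, $\psi^t$ is solenoidal and $\langle\Phi^*w,\psi\rangle=\langle w,\psi^t\rangle$. Moreover $\partial_t\psi^t=-[Y,\psi^t]$, whence $\langle w,\partial_t\psi^t\rangle=\langle\cL_Yw,\psi^t\rangle$. Testing \eqref{weq} with $\psi-\psi^t$, which is supported in $B_R$, we find
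\[
\frac{\rm d}{{\rm d}t}\langle h,\psi\rangle=\langle H-\cL_Yw,\psi-\psi^t\rangle-\langle\cL_Yw,\psi^t\rangle=\langle h_1-\cL_Yw,\psi\rangle .
\]
Thus, for fixed $n$, $\Pi h$ is Lipschitz with values in $X$, and
\[
-\Pi\cL_Yw=\partial_t\Pi h-\Pi h_1 .
\]
Insert this in the integral form of \eqref{weq} and integrate by parts in time. Since $w-\Pi h=\Pi\Phi^*w$, we get
\begin{align*}
\Pi\Phi(t)^*w(t)-e^{-tA}u_0={}&-\int_0^tAe^{-(t-s)A}\Pi h(s)\dd s-Q(w,w)(t)\\
&-\int_0^te^{-(t-s)A}\Pi\big(h_1+F^\out[w]\big)(s)\dd s .
\end{align*}
By \eqref{S2}, \eqref{boot} and \eqref{hbound}, the three terms on the right have norms at most $C_M\delta^\alpha$, $C_M\delta^{1/4}$ and $C_M\delta$, respectively.
\end{proof}

\subsection{Proof of the doubling property}

\begin{proof}[Proof of Proposition \ref{transport}]
The map $\cT_e$ is continuous on $X$. An arbitrarily short free evolution turns any state into a nearby smooth one. It is therefore enough to show that $\cT_eu_0\in\overline{\cA_\tau(u_0)}$ for all $\tau>0$ and all $u_0\in X\cap C^\infty(\overline\Omega)$.

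Let $C_0\geq1$ bound the norm of $\Pi\Phi(t)_*$ on $X$, uniformly in $n$ and $t$, and take $M:=C_0\|u_0\|_p+1$. Since $\Phi_*$ preserves gradients, $w=\Pi\Phi_*\Pi\Phi^*w$. As long as \eqref{boot} holds, Lemma \ref{global} yields
\begin{equation}\label{close}
\|w(t)-\Pi\Phi(t)_*u_0\|_p\leq C_0\Big(C_M\delta^\alpha+\sup_{s\leq\delta}\|e^{-sA}u_0-u_0\|_p\Big).
\end{equation}
The right-hand side tends to zero as $n\to\infty$. For large $n$ we thus have $\|w(t)\|_p\leq M-1/2$ on $[0,t_*]$. By continuity, $w$ exists and satisfies \eqref{boot} and \eqref{close} on all of $[0,\delta]$. In view of Proposition \ref{flows}(iii), $w(\delta)\to\cT_eu_0$ in $X$.

Since $Y(0)=Y(\delta)=0$, the solution in \eqref{uNS} goes from $u_0$ to $w(\delta)$. Its force is continuous in time with values in $L^p$, and it is supported in the active ball $B_1$. As $\cV$ is closed, the projection of this force belongs to $C([0,\delta];\cV)$. Proposition \ref{Goh} shows that $w(\delta)\in\overline{\cA_\tau(u_0)}$ whenever $\delta<\tau$. It remains to let $n\to\infty$.
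\end{proof}

\begin{proof}[Proof of Theorem \ref{double}]
The linear maps $\cT_e$ and $\cT_{-e}$ are inverse to each other on $X$. For $v\in\cV$ and $\lambda\in\cR$,
\[
\cT_e(\cT_{-e}u+\lambda v)=u+\lambda\cT_ev .
\]
By Proposition \ref{transport} and Lemma \ref{comp}, it follows that $\cT_ev\in\cV$. Take $v=\Pi\chi$ with $\chi\in C_c^\infty(B_1)$. On $B_1$, the map $\exp Z_e$ is the translation by $e$, so $\cT_ev=\Pi\big(\chi(\cdot-e)\big)$. Hence $B(e,1)$ is active for every unit vector $e$. These balls, together with $B_1$, cover $B_2$.
\end{proof}

\section{A finite-dimensional space of controls}\label{SecFinite}

If $E=C_c^\infty(\omega;\cR^d)$, then $\omega$ is active by \eqref{EinV}. This choice suffices for Lions' original question. Here we show that a finite-dimensional space already produces an active ball.

After a translation and a dilation, assume that $B_4\subset\omega$. Choose the following fields:
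\begin{itemize}
\item solenoidal $a_i\in C_c^\infty(B_4)$ equal to $e_i$ on $B_3$, for $i=1,\dots,d$;
\item $b_{ij}:=\dv(\theta\exp(-|x|^2)\,e_i\wedge e_j)$ for $i<j$, where $\theta\in C_c^\infty(B_3)$ equals $1$ on $B_2$;
\item a solenoidal $c\in C_c^\infty(B_2)$ equal to $e_1$ on $B_1$;
\item $f_*:=c\cdot\nabla c+\sum_ia_i\cdot\nabla a_i$;
\item $\beta K$, where $\beta\in C_c^\infty(B_1)$ is fixed, nonnegative and nonzero, and $K$ runs over a basis of the infinitesimal rigid motions of $\cR^d$.
\end{itemize}
Let $E$ be their span. Its dimension is at most $d+\frac{d(d-1)}2+2+\frac{d(d+1)}2=d^2+d+2$.

\begin{proposition}\label{seed}
For this space $E$, the ball $B_1$ is active.
\end{proposition}

Put $\cV_c:=\cV\cap C_c^\infty(\Omega)$, $\cN(\zeta):=\Pi(\zeta\cdot\nabla\zeta)$ and $L_\zeta v:=\Pi(\zeta\cdot\nabla v+v\cdot\nabla\zeta)$. We need the saturation rule of \cite{AS,GHM}, which we prove in our setting.

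\begin{lemma}\label{sat}
If $\zeta\in\cV_c$, then $-\cN(\zeta)\in\cC$. If in addition $\cN(\zeta)\in\cV$, then $L_\zeta v\in\cV$ for all $v\in\cV_c$.
\end{lemma}

\begin{proof}
Translate $u_0\in X$ by $\delta^{-1/2}\zeta$, let the state evolve freely for a time $\delta$, and translate back. The result is $\xi(\delta)$, where Goh's variable $\xi:=u-\delta^{-1/2}\zeta$ solves
\[
\xi+\cK\xi+Q(\xi,\xi)=e^{-tA}u_0-\int_0^te^{-(t-s)A}\big(\delta^{-1}\cN(\zeta)+\delta^{-1/2}A\zeta\big)\dd s,
\]
with $\cK\xi:=\delta^{-1/2}(Q(\zeta,\xi)+Q(\xi,\zeta))$. In $C([0,\delta];X)$, the right-hand side equals $\bar\xi+o(1)$, where $\bar\xi(t):=u_0-(t/\delta)\cN(\zeta)$.

By \eqref{S1} with $m=p$, we have $\|\cK^j\|\leq C^j/\Gamma(1+j/2)$ uniformly in $\delta$. Hence $(I+\cK)^{-1}$ is uniformly bounded. Furthermore $\cK\bar\xi\to0$. Indeed, $\cK\bar\xi=O(\delta^{1/2})$ when $u_0\in W^{1,p}$, and the general case follows by density. As the norm of $Q$ tends to zero, a contraction argument shows that $\xi$ exists on $[0,\delta]$ and that $\xi-\bar\xi\to0$. Thus $\xi(\delta)\to u_0-\cN(\zeta)$. Lemma \ref{comp}, applied to all multiples of $\zeta$, gives the first claim.

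For the second one, the cone $\cC$ contains $\lambda^2\cN(\zeta)-\cN(\lambda\zeta\pm\lambda^{-1}v)$. This tends to $\mp L_\zeta v$ as $\lambda\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{seed}]
\textit{Part I.}
The vectors $-\cN(c)$ and $-\cN(a_i)$ lie in $\cC$, and their sum $-\Pi f_*$ lies in $\cV$. Hence each of them lies in $\cV$, and Lemma \ref{sat} applies to $c$ and to the $a_i$. If $v\in\cV_c$ is supported in $B_3$, then $L_{a_i}v=\partial_iv$. So $\cV_c$ contains all derivatives of the $b_{ij}$. On $B_2$, their linear combinations give all the fields $\dv(\exp(-|x|^2)P)$ with $P$ an antisymmetric matrix of polynomials.

Let $\Psi\in C_c^\infty(B_1)$ be an antisymmetric matrix field. Approximate $\exp(|x|^2)\Psi$ by such matrices $P$ in $C^2(\overline{B_2})$. The vector $L_cv$ depends only on the restriction of $v$ to $B_2$, and it does so continuously in the $C^1$ norm. Therefore
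\begin{equation}\label{dPsi}
\partial_1\dv\Psi=L_c\dv\Psi\in\cV_c .
\end{equation}

\textit{Part II.}
Let $\chi\in C_c^\infty(B_1)$ be a real function, and let $e,\kappa$ be orthogonal unit vectors with $\kappa_1\neq0$. By \eqref{dPsi}, $\cV_c$ contains the real and imaginary parts of
\[
v_\lambda:=-\frac1{\lambda^2\kappa_1}\,\partial_1\dv\big(\chi\exp({\rm i}\lambda\kappa\cdot x)\,\kappa\wedge e\big)=\exp({\rm i}\lambda\kappa\cdot x)\big(\chi e+O(\lambda^{-1})\big),
\]
where the remainder is $O(\lambda^{-1})$ in $C^1$. The phase cancels in
\[
\operatorname{Re}v_\lambda\otimes\operatorname{Re}v_\lambda+\operatorname{Im}v_\lambda\otimes\operatorname{Im}v_\lambda=\operatorname{Re}(v_\lambda\otimes\overline{v_\lambda}),
\]
so this tensor tends to $\chi^2e\otimes e$ in $C^1$. By Lemma \ref{sat}, $-\Pi\dv(\chi^2e\otimes e)\in\cC$ for every unit $e\neq\pm e_1$, and by closedness for every unit $e$. The sum of these vectors over an orthonormal basis is $-\Pi\nabla\chi^2=0$, so each of them lies in $\cV$. Every test function is a difference of squares of test functions. It follows that $\Pi\dv S\in\cV$ for every symmetric matrix field $S\in C_c^\infty(B_1)$.

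\textit{Part III.}
Let $\ell\in X^*$ vanish on $\cV$, and represent $\ell\circ\Pi$ by a field $K\in L^{p'}(\Omega)$. By Part II, the symmetric gradient of $K$ vanishes in $B_1$. So $K$ coincides there with an infinitesimal rigid motion, and $\beta K\in E$. This gives $\int\beta|K|^2=0$, whence $K=0$ in $B_1$. The Hahn--Banach Theorem completes the proof.
\end{proof}

\section{Proof of the main results}\label{SecProof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $E$ as in Section \ref{SecFinite}, and let $U$ be the union of all active sets. It is active, and it is nonempty by Proposition \ref{seed}. Suppose that $U\neq\Omega$. Since $\Omega$ is connected, there is a point $x\in\Omega\cap\partial U$. Choose $x_0\in U$ so close to $x$ that $r:=\operatorname{dist}(x_0,\partial U)$ satisfies $B(x_0,2Rr)\subset\Omega$. Theorem \ref{double} gives $B(x_0,2r)\subset U$, which contradicts the definition of $r$. Hence $U=\Omega$. The closed space $\cV$ then contains all solenoidal test fields, so $\cV=X$. In other words, $\cA_\tau(u)$ is dense in $X$ for all $u\in X$ and $\tau>0$.

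We now adjust the final time. Choose a control of duration less than $T/2$ that drives $0$ to a state at distance less than $\eps$ from $u_1$. By Lemma \ref{stab}, it does the same for all initial states in a neighbourhood $O$ of $0$. By the same lemma, there is a neighbourhood $O'$ of $0$ from which free solutions exist and stay in $O$ on $[0,T]$. Drive $u_0$ into $O'$ in a time less than $T/2$, wait with zero force, and apply the chosen control so that it ends at time $T$. Finally, approximate the resulting control in $L^1(0,T;E)$ by elements of $C_c^\infty((0,T);E)$, and use Lemma \ref{stab} once more.
\end{proof}

For exact controllability we use the following particular case of the main theorem of Fern\'andez-Cara, Guerrero, Imanuvilov and Puel \cite{FGIP}.

\begin{theorem}[Local exact controllability]\label{local}
Let $d\in\{2,3\}$, and let $\bar u$ be a free solution that is smooth on $[T_0,T]\times\overline\Omega$, where $T_0<T$. There is $\eps_0>0$ such that every $u_*\in L^2_\sigma\cap L^{2d-2}$ with $\|u_*-\bar u(T_0)\|_{2d-2}\leq\eps_0$ admits a control $f\in L^2((T_0,T)\times\omega)$ and a weak solution of \eqref{NS} with $u(T_0)=u_*$ and $u(T)=\bar u(T)$.
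\end{theorem}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $p=6$. An unforced Leray solution issued from $u_0$ belongs to $H^1_0\cap L^2_\sigma\subset X$ at some time $t_0\in(0,T/4)$. From then on we use strong solutions. These are also weak solutions, by the linear Stokes theory, because $u\otimes u\in L^\infty(t_0,T;L^2)$.

Item (i) follows from Theorem \ref{main} on $[t_0,T]$ and the density of $X$ in $L^2_\sigma$. For (ii), note that $\bar u$ is smooth on $[T/2,T]\times\overline\Omega$ and that $2d-2\leq p$. Apply Theorem \ref{main} on $[t_0,T/2]$ with target $\bar u(T/2)$, and then Theorem \ref{local} with $T_0=T/2$.
\end{proof}

\section{Conclusion}

The Navier--Stokes system with the no-slip condition is globally approximately controllable in any time, from any open set, by finitely many fixed forces. In dimensions two and three, general forces in the same set also bring it exactly to any free strong trajectory. In the doubling argument, the only term that has to be adapted to the wall is the bounded Goh primitive $\Pi h$, and the linear estimate \eqref{S2} suffices for it.

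Our controls are obtained through nested limits, and the proof gives no useful bound on their size. It would be interesting to estimate this cost as $T\to0$, and to determine the least possible dimension of $E$.

\end{document}
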